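\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Kloosterman sums to square moduli]{Kloosterman sums to square moduli and the size of solutions of the Pell equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We obtain a power saving in sums of Kloosterman sums over square moduli, and in the Weyl sums formed from the roots of a quadratic congruence modulo squares. We deduce an asymptotic formula for the number of $D\le X$ whose Pell equation has fundamental solution at most $D^{1/2+\alpha}$, for $1/2<\alpha<8/15$. The constant is strictly larger than the one conjectured by Hooley.
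\end{abstract}

\maketitle

\section{Introduction}

Let $m$ and $n$ be nonzero integers, and let $S(m,n;c)$ be the classical Kloosterman sum. Kuznetsov \cite{Ku} showed by spectral methods that these sums cancel, with a power saving, as $c$ runs over all integers. His formula does not single out the moduli $c=z^2$. For such moduli the Kloosterman sum is essentially a sum over the roots of $y^2\equiv mn\pmod{z^2}$, and the question of cancellation becomes a question about the distribution of the fractions $y/z^2$.

The same fractions govern the small solutions of the Pell equation. For nonsquare $D>0$, let $\epsilon_D$ be the fundamental solution of $t^2-Du^2=1$, and put
\[
N^f(X,\alpha)=\#\{D\le X:\epsilon_D\le D^{1/2+\alpha}\}.
\]
Hooley \cite{H3} proved that $N^f(X,\alpha)\sim 4\pi^{-2}\alpha^2\sqrt X\log^2X$ for $0<\alpha\le1/2$. For larger $\alpha$ one must count roots of $t^2\equiv1\pmod{u^2}$ in intervals shorter than the modulus. Hooley conjectured (see also \cite{F,Xi}) that
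\begin{equation}\label{eq:hooley}
N^f(X,\alpha)\sim\frac{4\alpha-1}{\pi^2}\sqrt X\log^2X\qquad(1/2<\alpha\le1).
\end{equation}

This paper gives power savings for the roots of a quadratic congruence modulo squares, whether or not the polynomial is reducible (Theorems \ref{thm:irr} and \ref{thm:split}). One consequence is that
\[
\sum_{\substack{z\le Z\\ (z,2mn)=1}}\frac{S(m,n;z^2)}{z}\ll_{m,n,\eps}Z^{13/14+\eps}
\]
when $mn$ is not a square. When $mn$ is a square there is a main term of order $Z$. Another consequence is that, for $1/2<\alpha<8/15$,
\begin{equation}\label{eq:main}
N^f(X,\alpha)\sim\frac{4\alpha-1+(\fS-1)(\alpha-\frac12)^2}{\pi^2}\sqrt X\log^2X,
\end{equation}
where
\[
\fS=\frac76\prod_{p>2}\Bigl(1+\frac1{(p+1)^2}\Bigr)\approx1.33 .
\]
Thus \eqref{eq:hooley} is false, although it is correct to first order in $\alpha-1/2$. These applications are Theorems \ref{thm:kl} and \ref{thm:pell}. We do not obtain an asymptotic formula for $\alpha\ge8/15$.

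The source of the extra term can be seen in an example. The fundamental solution for $D=3$ is $2+\sqrt3$. Its square $7+2\sqrt{12}$ is the fundamental solution for $D=12$. In general, if $\epsilon_k=t+u\sqrt k$ and $j>1$ divides $t$, then $\epsilon_{j^2k}=\epsilon_k^2$. For every fixed $j$ and every $\alpha>1/2$, this construction supplies $\gg\sqrt X\log^2X$ of the integers counted by $N^f(X,\alpha)$.

We end with some remarks on earlier work. For roots of a quadratic congruence modulo $z$, a power saving goes back to Hooley \cite{H1}. His second method \cite{H2}, generalized by Kowalski and Soundararajan \cite{KS}, uses only the Chinese remainder theorem and saves powers of a logarithm. We know of no earlier power saving for the modulus $z^2$. In the reducible case the sums are made of the fractions $\bar a^2/b^2$, and the squares are too sparse for the bilinear estimates of \cite{DFI,BC}. Fouvry \cite{F} treated the ranges in which $a$ and $b$ have very different sizes, and so obtained a lower bound for $N^f(X,\alpha)$ with $\alpha>1/2$. Bourgain \cite{B1} and Xi \cite{Xi} improved this bound by treating part of the remaining range. Upper bounds are studied in \cite{FJ,Di}. As far as we know, no asymptotic formula was available for any $\alpha>1/2$.

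Our proof regards a root as a binary quadratic form, and moves the forms lying over each Farey interval into one fixed set by an element of $\mathrm{SL}_2(\Z)$. The phase then becomes linear. The combination of a Farey dissection with the large sieve is due to Bombieri and Iwaniec \cite{BI}, and the use of decoupling in their method is due to Bourgain \cite{B2}. The only deep result that we need is the cone decoupling theorem of Bourgain and Demeter \cite{BD}.

\section{Preliminaries}

We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$ and $\hat V(\theta)=\int V(t)e(-\theta t)\,dt$. The distance from a real number $t$ to $\Z$ is $\|t\|$. In a fraction $\bar a/b$, the bar denotes an inverse modulo $b$. The number $\eps>0$ is arbitrarily small and may change from line to line.

For a finite set $\Lambda\subset\R^3$ with complex coefficients $\gamma_\lambda$, let $\mathcal M(\Lambda)^6$ be the mean value over $v\in\R^3$ of $|\sum_{\lambda\in\Lambda}\gamma_\lambda e(\lambda\cdot v)|^6$.

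\begin{prp}[Decoupling for the cone \cite{BD}]\label{prp:dec}
Fix $C\ge1$ and let $P$ be large. Suppose that every point of $\Lambda$ has the form $(\rho\cos\phi,\rho\sin\phi,\tau)$ with $C^{-1}\le\rho\le C$ and $|\tau-\rho|\le CP^{-2}$. Then $\Lambda$ has a partition into sets $\Lambda_j$, on each of which $\phi$ is confined to an arc of length $O(1/P)$, such that
\[
\mathcal M(\Lambda)^2\ll P^\eps\sum_j\mathcal M(\Lambda_j)^2.
\]
\end{prp}

\begin{proof}
Theorem 1.2 of \cite{BD} states that $\|F\|_6^2\ll\delta^{-\eps}\sum_j\|F_j\|_6^2$. Here $\hat F$ is supported within $\delta$ of the cone $\tau=\rho$, $1\le\rho\le2$, and the $\hat F_j$ are its restrictions to sectors of aperture $\delta^{1/2}$. Divide $\Lambda$ into $O(1)$ parts and rescale, so that $1<\rho<2$. Take $\delta$ to be a large multiple of $P^{-2}$, and rotate so that no point lies on the boundary of a sector. Apply the theorem to $F(v)=\eta(v/T)\sum\gamma_\lambda e(\lambda\cdot v)$, where $\hat\eta$ is smooth and compactly supported. Then let $T\to\infty$.
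\end{proof}

\begin{prp}[Large sieve]\label{prp:ls}
Let $F$ be a trigonometric polynomial on $\T^3$ with frequencies in $\prod_i[-N_i,N_i]$, where $N_i\ge1$. Let $(v_g)$ be a finite family of points, at most $K$ of which lie in any box with sides $1/N_1,1/N_2,1/N_3$. Then
\[
\sum_g|F(v_g)|^2\ll KN_1N_2N_3\int_{\T^3}|F|^2.
\]
\end{prp}

\begin{proof}
We have $F=F*k$, where $k$ is a product of de la Vall\'ee Poussin kernels and $k(v)\ll\prod_iN_i(1+N_i\|v_i\|)^{-2}$. Cauchy's inequality gives $|F|^2\ll|F|^2*|k|$. Now sum over the points.
\end{proof}

Finally, the evaluation of Kloosterman sums by stationary phase \cite[Lemma 12.2]{IK} gives
\begin{equation}\label{eq:salie}
S(m,n;z^2)=z\sum_{\substack{y\bmod z^2\\ y^2\equiv mn}}e\Bigl(\frac{2y}{z^2}\Bigr)\qquad\text{for }(z,2mn)=1.
\end{equation}

\section{A mean value estimate for binary quadratic forms}

Fix a nonzero integer $\Delta$, on which implied constants may depend. Let $\cH\subset\R^3$ be the surface $x^2-4zw=\Delta$. We identify a point $Q=(z,x,w)$ with the form $Q(s,t)=zs^2-xst+wt^2$, and we put
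\[
\langle Q_1,Q_2\rangle=x_1x_2-2z_1w_2-2z_2w_1.
\]
This pairing is nondegenerate, and $\cH$ is given by $\langle Q,Q\rangle=\Delta$. By a \emph{line} we always mean a line contained in $\cH$.

\begin{lemma}\label{lem:lines}
\begin{enumerate}
\item[(a)] A line with two integer points has direction $(r^2,2rc,c^2)$ for some coprime integers $r,c$, and $Q(c,r)=0$ for every $Q$ on it. In particular, such a line exists only if $\Delta$ is a square.
\item[(b)] Let $\mathcal S\subset\cH\cap\Z^3$ satisfy $|\langle Q_1,Q_2\rangle|\le C$ for all $Q_1,Q_2\in\mathcal S$. Then either $|\mathcal S|\le(2C+1)^3$, or $\mathcal S$ lies in the union of two lines.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), let $u$ be a primitive integer vector along the line. Then $\langle u,u\rangle=\langle Q,u\rangle=0$. The first equation gives $\pm u=(r^2,2rc,c^2)$, and the second then reads $Q(c,r)=0$.

In (b), let $U$ be the span of $\mathcal S$. Suppose that the pairing is nondegenerate on $U$. Then a point of $\mathcal S$ is determined by its pairings with a basis chosen from $\mathcal S$, and these are integers in $[-C,C]$. Otherwise $U$ has dimension two, because $\Delta\ne0$. Hence $U=\R Q_1+\R u$, with $Q_1\in\mathcal S$ and $u$ in the radical. It follows that $U\cap\cH$ consists of the lines $\pm Q_1+\R u$.
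\end{proof}

Let $Z$ be large, let $1\le R_1,R_2\le Z^{1/4}$, and set $P=Z/(R_1R_2)$. Define $\cA=\cA(R_1,R_2)$ to be the set of points of $\cH$ with positive integer coordinates such that
\[
Z/4\le zR_1^2+xR_1R_2+wR_2^2\le4Z.
\]
Here $x\le4P$ and $4zw=x^2-\Delta>0$, so the divisor bound gives
\begin{equation}\label{eq:size}
|\cA|\ll P^{1+\eps}.
\end{equation}

\begin{theorem}\label{thm:mean}
Let $L\ge1$, and suppose that $\cA'\subset\cA$ has at most $L$ points on each line. If $|\gamma_Q|\le1$, then
\[
\int_{\T^3}\Bigl|\sum_{Q\in\cA'}\gamma_Qe(Q\cdot v)\Bigr|^6dv\ll L^2P^{3+\eps}.
\]
\end{theorem}

\begin{proof}
Put $(\tilde z,\tilde x,\tilde w)=(zR_1^2,xR_1R_2,wR_2^2)/Z$, and map $Q$ to
\[
(\tilde x,\ \tilde z-\tilde w,\ \tilde z+\tilde w)=(\rho\cos\phi,\ \rho\sin\phi,\ \tau).
\]
This map is linear and invertible, so it preserves mean values. We have $\rho^2-\tau^2=\Delta P^{-2}$, and $\tau\asymp1$ on $\cA$. Therefore Proposition \ref{prp:dec} applies.

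For two points in the same set $\Lambda_j$,
\[
\langle Q_1,Q_2\rangle=P^2\bigl(\rho_1\rho_2\cos(\phi_1-\phi_2)-\tau_1\tau_2\bigr)\ll1.
\]
By Lemma \ref{lem:lines}(b), the set $\Lambda_j$ has $n_j\ll L$ elements. The trivial bound and Parseval's identity give $\mathcal M(\Lambda_j)^6\le n_j^5$. The integral is therefore
\[
\ll P^\eps\Bigl(\sum_jn_j^{5/3}\Bigr)^3\ll P^\eps L^2|\cA|^3,
\]
and \eqref{eq:size} finishes the proof.
\end{proof}

\section{Roots of quadratic congruences to square moduli}

Let $f\in\Z[y]$ be a monic quadratic polynomial with discriminant $\Delta\ne0$, and fix a positive multiple $q$ of $\Delta$. Implied constants may depend on $f$, $q$ and $\eps$. For a smooth function $V$ supported in $[1,4]$, put
\[
\|V\|_*=\int|\hat V(\theta)|(1+|\theta|)^{1/6}d\theta+\int|V'(t)|\,dt.
\]
Throughout this section $Z$ is large and $h$ is an integer with $1\le|h|\le Z^{1/4}$.

\begin{theorem}\label{thm:irr}
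If $\Delta$ is not a square, then
\[
\sum_{(z,q)=1}V\Bigl(\frac zZ\Bigr)\sum_{\substack{y\bmod z^2\\ f(y)\equiv0}}e\Bigl(\frac{hy}{z^2}\Bigr)\ll\|V\|_*Z^{11/12+\eps}.
\]
\end{theorem}

In the reducible case we need only $f(y)=y^2-y$, for which $\Delta=1$. Its roots modulo $z^2$ correspond to the factorizations $z=ab$ with $(a,b)=1$. The root attached to $(a,b)$ satisfies $y\equiv0\pmod{a^2}$ and $y\equiv1\pmod{b^2}$, so that $y/z^2\equiv\bar a^2/b^2\pmod1$.

\begin{theorem}\label{thm:split}
For $1\le A\le Z^{1/4}$ we have
\[
\sum_{\substack{a,b>A\\ (a,b)=(ab,q)=1}}V\Bigl(\frac{ab}Z\Bigr)e\Bigl(\frac{h\bar a^2}{b^2}\Bigr)\ll\|V\|_*\Bigl(Z^{15/16+\eps}+\sum_{\substack{r\mid2h,\ r>A\\ (r,q)=1}}\frac Zr\Bigr).
\]
\end{theorem}

We first transfer the sums to $\cH$. Let $(z,\Delta)=1$. By Hensel's lemma, each root $y_0$ of $f$ modulo $z$ lifts to exactly one root $y$ modulo $z^2$. Choose the representative $y_0$ for which $x=f'(y_0)$ lies in $[0,2z)$, and put $w=f(y_0)/z$. In this way the roots correspond bijectively to the integer points $Q=(z,x,w)$ of $\cH$ for which
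\[
\xi=\frac{x}{2z}
\]
lies in $[0,1)$. Note that $w=z\xi^2-\Delta/(4z)$.

Let $\mathcal Q$ be the set of all integer points of $\cH$ with $Z\le z\le4Z$ and $0\le\xi<1$. It has $O(Z^{1+\eps})$ elements.

\begin{lemma}\label{lem:phase}
Put $\kappa=-2h/\Delta$. There is a function $\psi$ on $(\Z/q\Z)^3$, bounded by $1$ and vanishing when $(z,q)>1$, such that
\[
e(hy/z^2)=\psi(Q)e(\kappa z\xi^3)+O(|h|/Z)
\]
for all $Q\in\mathcal Q$ with $(z,q)=1$.
\end{lemma}

\begin{proof}
We have $f(y_0+zt)\equiv z(w+xt)\pmod{z^2}$ and $x^2\equiv\Delta\pmod z$. Hence, modulo $1$,
\[
\frac y{z^2}\equiv\frac{y_0}{z^2}-\frac{xw\bar\Delta}z\equiv\frac{y_0}{z^2}+\frac{xw\bar z}\Delta-\frac{xw}{\Delta z}.
\]
Moreover $y_0\ll Z$ and $xw/z=2z\xi^3+O(1/Z)$. We take $\psi(Q)=e(hxw\bar z/\Delta)$ for $(z,q)=1$.
\end{proof}

The errors in Lemma \ref{lem:phase} add up to $O(\|V\|_*Z^{1/4+\eps})$, which is negligible.

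Put $R=Z^{1/4}$, and divide $[0,1]$ at the Farey fractions with denominator at most $R$. Let $\xi_1=c_1/d_1<\xi_2=c_2/d_2$ be consecutive fractions. Then $c_2d_1-c_1d_2=1$ and $d_1+d_2>R$. To this interval we attach the linear map $g$ that sends $Q'=(z',x',w')$ to the form
\begin{equation}\label{eq:g}
Q=z'L_1^2+x'L_1L_2+w'L_2^2,\qquad L_i=d_is-c_it.
\end{equation}
It preserves $\Z^3$ and $\cH$. Comparing coefficients, we find
\begin{equation}\label{eq:coef}
\begin{aligned}
z&=z'd_1^2+x'd_1d_2+w'd_2^2,\\
z\xi&=z'd_1^2\,\xi_1+x'd_1d_2\,\frac{\xi_1+\xi_2}2+w'd_2^2\,\xi_2.
\end{aligned}
\end{equation}
The inverse map is given by
\begin{equation}\label{eq:inv}
\begin{gathered}
z'=d_2^2\Bigl(z(\xi_2-\xi)^2-\frac\Delta{4z}\Bigr),\qquad w'=d_1^2\Bigl(z(\xi-\xi_1)^2-\frac\Delta{4z}\Bigr),\\
x'=2d_1d_2\Bigl(z(\xi-\xi_1)(\xi_2-\xi)+\frac\Delta{4z}\Bigr).
\end{gathered}
\end{equation}
Call $Q\in\mathcal Q$ \emph{interior} if $Q=gQ'$ for some $g$ and some $Q'$ with positive coordinates.

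\begin{lemma}\label{lem:farey}
\begin{enumerate}
\item[(a)] If $Q=gQ'$ is interior, then $\xi$ and all real roots of $Q(s,1)$ lie in $(\xi_1,\xi_2)$. In particular $g$ is unique.
\item[(b)] A point $Q\in\mathcal Q$ fails to be interior if and only if $Q(s,1)$ vanishes at one of the Farey fractions.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:coef}, $\xi$ is a mean, with positive weights, of $\xi_1$, $\xi_2$ and their midpoint. For $s$ outside $(\xi_1,\xi_2)$ we have $L_1L_2\ge0$ at $(s,1)$, and so $Q(s,1)>0$ by \eqref{eq:g}. This proves (a) and one direction of (b).

Suppose that $Q$ is not interior. By \eqref{eq:inv}, some Farey fraction $c/d$ satisfies $|\xi-c/d|\le|\Delta|^{1/2}/Z$. Then the integer
\[
Q(c,d)=d^2\bigl(z(c/d-\xi)^2-\Delta/(4z)\bigr)
\]
is $O(R^2/Z)$, and so it vanishes.
\end{proof}

For powers of two $R_1,R_2\le R$, let $G(R_1,R_2)$ be the set of $g$ with $R_i\le d_i<2R_i$ for $i=1,2$. There are $O(\log^2Z)$ such classes. If $g$ is in this class and $Q=gQ'$ is interior, then $Q'\in\cA(R_1,R_2)$ by \eqref{eq:coef}. Thus one set of points $Q'$ serves for the whole class.

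\begin{prp}\label{prp:class}
Suppose that $\cA'\subset\cA(R_1,R_2)$ has at most $L\ge1$ points on each line. Then, writing $Q=gQ'$,
\[
\sum_{g\in G(R_1,R_2)}\ \sum_{Q'\in\cA'}V\Bigl(\frac zZ\Bigr)\psi(Q)e(\kappa z\xi^3)\ll\|V\|_*L^{1/3}Z^{11/12+\eps}.
\]
\end{prp}

\begin{proof}
We assume that $R_1\le R_2$. In the other case one exchanges the indices $1,2$ and the coordinates $z',w'$. If the class is nonempty, then $R_2\asymp R$ and $P\asymp Z/(R_1R)$. Each $g$ is determined by $c_1/d_1$, so the class has $O(R_1^2)$ elements. By \eqref{eq:size}, the double sum has $O(Z^{1+\eps}R_1/R)$ terms.

We begin by making the phase linear. Put
\[
\ell_g(Q)=\xi_1^3z-\tfrac32\xi_1^2x+3\xi_1w.
\]
Since $|\xi-\xi_1|\le1/(d_1d_2)$, we have
\[
z\xi^3-\ell_g(Q)=z(\xi-\xi_1)^3+O(1/Z)\ll R/R_1^3.
\]
Using $|e(t)-1|\ll|t|^{1/3}$, we see that replacing $z\xi^3$ by $\ell_g(Q)$ changes the sum by
\[
\ll\|V\|_*Z^{1+\eps}\frac{R_1}R\Bigl(\frac{|h|R}{R_1^3}\Bigr)^{1/3}\le\|V\|_*Z^{1+\eps}R^{-1/3}.
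\]
This is acceptable.

Next we divide the class into $O(Z^\eps)$ subclasses $G$, on each of which $g\bmod q$ and $k=(d_1,2h)$ are constant. Then
\begin{equation}\label{eq:G}
|G|\ll R_1^2/k,
\end{equation}
and the polynomial
\[
F(v)=\sum_{Q'\in\cA'}\psi(gQ')e(Q'\cdot v)
\]
is the same for all $g\in G$. By Fourier inversion, the contribution of $G$ is
\[
\int\hat V(\theta)\sum_{g\in G}F(v_g)\,d\theta,
\]
where $v_g=v_g(\theta)$ is defined by $Q'\cdot v_g=\kappa\ell_g(gQ')+\theta z/Z$. Since $g(1,0,0)=(d_1^2,2c_1d_1,c_1^2)$, the first coordinate of $v_g$ is
\begin{equation}\label{eq:first}
-\frac{2hc_1^3}{\Delta d_1}+\frac{\theta d_1^2}Z.
\end{equation}

We claim that an arc of $\T$ of length $R_1^2/Z$ contains \eqref{eq:first} for at most
\begin{equation}\label{eq:K}
K\ll(1+|\theta|)kZ^\eps
\end{equation}
elements $g\in G$. Indeed, $R_1^2/Z\le R_1^{-2}$, so the fraction $2hc_1^3/(\Delta d_1)$ is confined to an arc of length $O((1+|\theta|)R_1^{-2})$. Its denominator is $O(R_1)$, so it takes $O(1+|\theta|)$ values modulo $1$. Fix one of them. Its reduced denominator is $|\Delta|d_1/(2hc_1^3,\Delta d_1)$, and this greatest common divisor divides $2h\Delta$. Hence there are $O(Z^\eps)$ choices for $d_1$. Once $d_1$ is chosen, $c_1^3$ is determined modulo $d_1/k$. As $(c_1,d_1)=1$, this leaves $O(kZ^\eps)$ choices for $c_1$. The claim follows.

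The frequencies of $F^3$ lie in a box with half-sides $12Z/R_1^2$, $12P$ and $12Z/R_2^2$. Their product is $O(P^3)$. Proposition \ref{prp:ls} and Theorem \ref{thm:mean} therefore give
\[
\sum_{g\in G}|F(v_g)|^6\ll KL^2P^{6+\eps}.
\]
By H\"older's inequality, \eqref{eq:G} and \eqref{eq:K},
\[
\sum_{g\in G}|F(v_g)|\ll(1+|\theta|)^{1/6}L^{1/3}R_1^{5/3}PZ^\eps.
\]
Finally $R_1^{5/3}P\ll ZR^{-1/3}=Z^{11/12}$, and we integrate over $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
By Lemma \ref{lem:farey}, every point of $\mathcal Q$ is interior, for a unique $g$. By Lemma \ref{lem:lines}(a), Proposition \ref{prp:class} applies with $\cA'=\cA$ and $L=1$. Sum over the classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The form attached to $(a,b)$ has the roots $y_0/z$ and $(y_0-1)/z$, whose reduced denominators are $b$ and $a$. Thus $Q=(as-c't)(bs-ct)$ for some integers $c,c'$. Both roots lie in $[0,1]$, so $Q$ is interior exactly when $\min(a,b)>R$.

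The lines through $Q$ are obtained by adding multiples of $(bs-ct)^2$ or of $(as-c't)^2$. Their points in $\mathcal Q$ are the pairs $(a+nb,b)$, respectively $(a,b+na)$, with $n\in\Z$. We call these sets \emph{progressions}, of modulus $b$ and $a$ respectively. In a progression of modulus $r<\sqrt Z$, every pair has smaller entry $r$. Distinct progressions of this kind are therefore disjoint.

Put $L=\lfloor Z^{1/16}\rfloor$. In each class, obtain $\cA'$ from $\cA$ by deleting every line that contains more than $L$ points of $\cA$. By Proposition \ref{prp:class}, the interior points that remain contribute $O(\|V\|_*Z^{15/16+\eps})$.

Suppose that $Q=gQ'$ is interior and that $Q'$ lies on a deleted line. The image of this line has a direction $(r^2,2rc,c^2)$, and it meets $\mathcal Q$ in a progression of modulus $r>R$. Since $0<z\le16Z$ on $g\cA$, we have $Lr^2\le16Z$. Every member of the progression is then interior and has the root $c/r$. By Lemma \ref{lem:farey}(a) it belongs to the same $g$, so it too has been deleted.

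Consequently the terms not yet estimated, including those that are not interior, form a disjoint union of complete progressions. Their moduli satisfy
\[
A<r\le4\sqrt{Z/L},\qquad(r,q)=1.
\]

Since $\bar a^2/b^2+\bar b^2/a^2\equiv(ab)^{-2}\pmod1$, the sum over a progression is, up to a negligible error,
\[
\sum_{\substack{s\equiv s_0\bmod r\\ (s,q)=1}}V\Bigl(\frac{rs}Z\Bigr)e\Bigl(\pm\frac{h\bar s^2}{r^2}\Bigr),\qquad(s_0,r)=1.
\]
Divide it into residue classes $s=s_1+qrn$. On each class $\bar s^2\equiv\bar s_1^2-2qrn\bar s_1^3\pmod{r^2}$, so the phase is linear in $n$. By partial summation the sum is
\[
\ll\|V\|_*\min\Bigl(\frac Z{r^2},\ \Bigl\|\frac{2hq\bar s_0^3}r\Bigr\|^{-1}\Bigr).
\]
If $r\mid2h$, the total over $s_0$ is $O(\|V\|_*Z/r)$. Otherwise put $r^*=r/(r,2h)>1$. The fraction $2hq\bar s_0^3/r$ is then a nonzero multiple of $1/r^*$ modulo $1$, and it takes each value $O(r^{1+\eps}/r^*)$ times. The total over $s_0$ is $O(\|V\|_*r^{1+\eps})$ in this case. Summing the latter bound over $r$ gives $O(\|V\|_*Z^{1+\eps}/L)$, as required.
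\end{proof}

\section{Kloosterman sums and the Pell equation}

The application to Kloosterman sums requires only the removal of the smooth weight.

\begin{theorem}\label{thm:kl}
Fix nonzero integers $m,n$. Then
\[
\sum_{\substack{z\le Z\\ (z,2mn)=1}}\frac{S(m,n;z^2)}z=
\begin{cases}
O(Z^{13/14+\eps})&\text{if $mn$ is not a square,}\\[1mm]
\dfrac{\varphi(2l)}lZ+O(Z^{53/56+\eps})&\text{if $mn=l^2$, $l>0$.}
\end{cases}
\]
\end{theorem}

\begin{proof}
Divide the range dyadically and smooth the endpoints on the scale $Z/T$. By \eqref{eq:salie} this costs $O(Z^{1+\eps}/T)$. The resulting weight satisfies $\hat V(\theta)\ll\min(1,|\theta|^{-1},T\theta^{-2})$, and so $\|V\|_*\ll T^{1/6}$. If $mn$ is not a square, apply Theorem \ref{thm:irr} to $y^2-mn$ and take $T=Z^{1/14}$.

If $mn=l^2$, the roots in \eqref{eq:salie} are $l(2y-1)$ with $y^2\equiv y$. Up to a negligible error the summand is $\sum e(4l\bar a^2/b^2)$, taken over the coprime factorizations $z=ab$. The terms $a=1$ and $b=1$ give the main term. To the others we apply Theorem \ref{thm:split} with $h=4l$, $q=2l$ and $A=1$. The sum over $r$ is empty, and we take $T=Z^{3/56}$.
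\end{proof}

We turn to the Pell equation. Consider a solution of $t^2-Du^2=1$ in positive integers. If $u$ is even, put $(\nu,z,y)=(1,u/2,(t+1)/2)$. If $u$ is odd, put $(\nu,z,y)=(2,u,t+1)$. In both cases
\[
y(y-\nu)=Dz^2,\qquad(z,\nu)=1.
\]
It follows that the triples $(D,t,u)$ correspond bijectively to the quadruples $(\nu,a,b,y)$ of positive integers with $\nu\in\{1,2\}$ and
\begin{equation}\label{eq:quad}
(a,b)=(ab,\nu)=1,\qquad y>\nu,\qquad a^2\mid y,\qquad b^2\mid y-\nu,
\end{equation}
where $z=ab$. Let $M(X,\alpha)$ be the number of these quadruples with $ab\le X^\alpha$ and $y\le ab\sqrt X$. Write
\[
\mathcal X=\frac8{\pi^2}\sqrt X\log^2X,\qquad\beta=\frac12\Bigl(\alpha-\frac12\Bigr).
\]

\begin{prp}\label{prp:M}
For $0<\alpha\le1/2$ we have $M(X,\alpha)\sim\frac12\alpha^2\mathcal X$. For $1/2<\alpha<8/15$ we have
\[
M(X,\alpha)\sim\bigl(\tfrac18+\beta+\tfrac12\fS\beta^2\bigr)\mathcal X.
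\]
\end{prp}

\begin{proof}
Coprime pairs have density $6/\pi^2$, and odd coprime pairs have density $2/\pi^2$. Hence, for a fixed polygon $\Omega$ in the positive quadrant,
\begin{equation}\label{eq:area}
\sum_\nu\ \sum_{\substack{(a,b)=(ab,\nu)=1\\ (\log a,\log b)\in\Omega\log X}}\frac{\sqrt X}{ab}=(\operatorname{area}\Omega+o(1))\mathcal X.
\end{equation}
We distinguish three cases.

\smallskip
\emph{Case 1: $ab\le\sqrt X$.} There are $\sqrt X/(ab)+O(1)$ values of $y$, and the errors add up to $O(\sqrt X\log X)$. By \eqref{eq:area} this proves the first assertion. When $\alpha>1/2$, this case contributes $(\frac18+o(1))\mathcal X$.

\smallskip
\emph{Case 2: $\sqrt X<ab\le X^\alpha$ and $a,b>X^{1/10}$.} Here the condition $y>\nu$ is the same as $y>0$. Let $F$ be smooth with compact support. Summing over the $y$ that satisfy the congruences in \eqref{eq:quad}, we have by Poisson summation
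\[
\sum_yF\Bigl(\frac y{z\sqrt X}\Bigr)=\frac{\sqrt X}z\sum_{h\in\Z}\hat F\Bigl(\frac{h\sqrt X}z\Bigr)e\Bigl(\frac{\nu h\bar a^2}{b^2}\Bigr).
\]
Multiply by a member $V(z/Z)$ of a nonnegative smooth dyadic partition of unity, with $\sqrt X\ll Z\ll X^\alpha$, and sum over $a$ and $b$. The weights
\[
V_h(t)=t^{-1}V(t)\hat F\bigl(h\sqrt X/(tZ)\bigr)
\]
satisfy $\|V_h\|_*\ll_j(1+|h|\sqrt X/Z)^{-j}$ for every $j$. In particular, the terms with $|\nu h|>Z^{1/4}$ are negligible. By Theorem \ref{thm:split} with $q=\nu$ and $A=X^{1/10}$, the other terms with $h\ne0$ contribute
\[
\ll Z^{15/16+\eps}+Z^{1+\eps}X^{-1/10}.
\]
This is $O(\sqrt X)$ because $\alpha<8/15$.

Now take for $F$ majorants and minorants of the characteristic function of $[0,1]$, with $\hat F(0)$ arbitrarily close to $1$. Likewise bound the characteristic function of $(\sqrt X,X^\alpha]$ above and below by sums of the weights $V(z/Z)$. The terms $h=0$ are evaluated by \eqref{eq:area}, the area being $\int_{1/2}^\alpha(v-\frac15)\,dv$. So this case contributes
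\begin{equation}\label{eq:case2}
\bigl(\tfrac35\beta+2\beta^2+o(1)\bigr)\mathcal X.
\end{equation}

\smallskip
\emph{Case 3: $\sqrt X<ab\le X^\alpha$ and $r=\min(a,b)\le X^{1/10}$.} Let $s=\max(a,b)$. Write $y=ks^2$ if $s=a$, and $y=ks^2+\nu$ if $s=b$. Then $k\ge1$, $(rs,\nu)=1$ and
\[
ks^2\equiv\pm\nu\pmod{r^2},
\]
with the plus sign when $s=a$. The number of solutions $s$ modulo $r^2$ is
\[
\rho=\sum_\chi\chi(\pm\nu k),
\]
where $\chi$ runs over the real characters modulo $r^2$. Apart from at most one value, the range of $s$ is
\[
\sqrt X/r<s\le\min\bigl(X^\alpha/r,\ r\sqrt X/k\bigr).
\]
This forces $k<r^2$. For such $k$ the number of admissible $s$ is
\[
\frac{\rho\sqrt X}{\nu r}\Bigl(\frac1{\max(k,r^2X^{-2\beta})}-\frac1{r^2}\Bigr)+O(\rho).
\]
Since $\sum_{k<r^2}\rho\le r^2$, the contribution of this case is $\sqrt X\,(\Sigma+O(\log X))$, where
\[
\Sigma=\sum_{\nu,\pm}\ \sum_{\substack{r\le X^{1/10}\\ (r,\nu)=1}}\ \sum_{k<r^2}\ \sum_\chi\frac{\chi(\pm\nu k)}{\nu r\max(k,r^2X^{-2\beta})}.
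\]
We write $\Sigma=\Sigma_0+\Sigma_1+\Sigma_2$. Here $\Sigma_0$ contains the terms with $\chi$ principal. Of the other terms, $\Sigma_1$ contains those for which $\pm\nu k$ is not a square, and $\Sigma_2$ contains the rest.

By M\"obius inversion,
\[
\sum_{\substack{k<r^2\\ (k,r)=1}}\frac1{\max(k,r^2X^{-2\beta})}=\frac{2\varphi(r)}r\min(\log r,\beta\log X)+O\Bigl(\sum_{l\mid r}\frac{\log2l}l\Bigr).
\]
Also $\sum_\nu\nu^{-1}\sum_{r\le Y,\,(r,\nu)=1}\varphi(r)r^{-2}\sim8\pi^{-2}\log Y$. Counting both signs, and noting that $4\int_0^{1/10}\min(v,\beta)\,dv=\frac25\beta-2\beta^2$, we get
\begin{equation}\label{eq:sigma0}
\sqrt X\,\Sigma_0=\bigl(\tfrac25\beta-2\beta^2+o(1)\bigr)\mathcal X.
\end{equation}

Next we show that $\Sigma_1\ll\log X$. Restrict $k$ to a dyadic range $K\le k<2K$. On integers prime to $r$ we have $\chi=\chi_2\cdot\left(\frac{\cdot}d\right)$, where $d$ is an odd squarefree divisor of $r$ and $\chi_2$ is a character modulo $(8,r^2)$.

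Suppose first that $d\le K$. Let $\tau_K(r)$ be the number of divisors of $r$ up to $2K$. There are $O(\tau_K(r))$ characters in question. For each of them we remove the condition $(k,r)=1$ by M\"obius inversion and apply the P\'olya--Vinogradov inequality. The sum of $\chi(k)$ over any subinterval of $[K,2K)$ is then $O(\tau_K(r)K^{1/2}\log2K)$. The $O(K^{1/2})$ excluded values of $k$ do not affect this bound. By partial summation, these terms contribute
\[
\ll K^{-1/2}(\log2K)\sum_{r\le X}\frac{\tau_K(r)^2}r\ll K^{-1/2}(\log2K)^4\log X.
\]

Suppose now that $d>K$. We fix $k$, $r/d$ and $\chi_2$, and sum over $d$. Since $n=\pm\nu k$ is not a square, $d\mapsto\left(\frac nd\right)$ is a nonprincipal character modulo $4|n|$. Therefore
\[
\sum_{\substack{d\le Y\\ d\text{ odd}}}\mu^2(d)\Bigl(\frac nd\Bigr)\ll\sum_l\min\Bigl(\frac Y{l^2},\ K^{1/2}\log2K\Bigr)\ll Y^{1/2}K^{1/4}\log2K.
\]
By partial summation, these terms contribute $O(K^{-1/4}\log2K\log X)$. Summing both estimates over dyadic $K$ gives $\Sigma_1\ll\log X$.

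In $\Sigma_2$ the sign is plus and $k=\nu j^2$. Let $\varrho(r)$ be the number of real characters modulo $r^2$. The nonprincipal characters sum to $\varrho(r)-1$ if $(r,\nu j)=1$, and to zero otherwise. The function $\varrho$ is multiplicative. It equals $2$ at odd prime powers and at $2$, and it equals $4$ at higher powers of $2$. Comparison of its Dirichlet series with $\zeta(s)^2/\zeta(2s)$ gives
\[
\sum_{\substack{r\le Y\\ (r,n)=1}}\varrho(r)\sim\frac8{\pi^2}\omega(n)Y\log Y,\qquad\omega(n)=\prod_{p\mid n}\omega(p),
\]
where $\omega(2)=1/4$ and $\omega(p)=(p-1)/(p+1)$ for odd $p$.

For fixed $\nu$ and $j$, the contribution to $\sqrt X\,\Sigma_2$ is therefore asymptotic to $\frac12\beta^2\omega(\nu j)(\nu j)^{-2}\mathcal X$. It is also $O(j^{-2}\mathcal X)$ uniformly in $j$, so we may sum over $j$. We have
\[
\sum_{\nu,j}\frac{\omega(\nu j)}{(\nu j)^2}=\Bigl(\frac{13}{12}+\frac1{12}\Bigr)\prod_{p>2}\Bigl(1+\frac{\omega(p)}{p^2-1}\Bigr)=\fS.
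\]
Thus $\sqrt X\,\Sigma_2\sim\frac12\fS\beta^2\mathcal X$. Adding this to Case 1, \eqref{eq:case2} and \eqref{eq:sigma0} proves the proposition.
\end{proof}

\begin{theorem}\label{thm:pell}
For each fixed $\alpha$ with $1/2<\alpha<8/15$, the asymptotic formula \eqref{eq:main} holds as $X\to\infty$. In particular, \eqref{eq:hooley} fails for every such $\alpha$.
\end{theorem}

\begin{proof}
Let $N(X,\alpha)$ count all positive solutions $(D,t,u)$, fundamental or not, with $D\le X$ and $t+u\sqrt D\le D^{1/2+\alpha}$. In the notation of \eqref{eq:quad},
\[
y-2<z\sqrt D<y,\qquad z\sqrt D<t+u\sqrt D<6z\sqrt D.
\]
Hence $N(X,\alpha)\le M((\sqrt X+2)^2,\alpha)$.

For a lower bound, fix $\alpha'<\alpha$ and $0<\lambda<1$. When $X$ is large, a quadruple counted by $M(X,\alpha')$ is counted by $N(X,\alpha)$ unless $D\le\lambda X$. So
\[
N(X,\alpha)\ge M(X,\alpha')-M\bigl((\sqrt{\lambda X}+2)^2,\alpha\bigr).
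\]
Letting $\alpha'\to\alpha$ and $\lambda\to0$, we see that both formulas of Proposition \ref{prp:M} hold with $N$ in place of $M$.

It remains to remove the solutions that are not fundamental. Since $\epsilon_D>2\sqrt D$, each such solution counted by $N(X,\alpha)$ is a square $\epsilon_D^2$. It is counted exactly when $\epsilon_D\le D^{1/2+\beta}$. All solutions counted by $N(X,\beta)$ are fundamental. Therefore
\[
N^f(X,\alpha)=N(X,\alpha)-N(X,\beta)\sim\bigl(\tfrac18+\beta+\tfrac12(\fS-1)\beta^2\bigr)\mathcal X,
\]
which is \eqref{eq:main}. The last assertion follows from $\fS>7/6$.
\end{proof}

\begin{remark}
The term $\nu=j=1$ of $\Sigma_2$ accounts for the squares $\epsilon_D^2$ removed in the last step. The other terms account for squares of units that lie in a larger order than $\Z[\sqrt D]$, as in the example of the introduction. Without them one recovers exactly Hooley's constant.
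\end{remark}

\end{document}
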